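\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\oo{\mathcal O}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\rk{\mathrm{rk}}
\newcommand\NL{\mathcal{NL}}
\newcommand\vb{\bar v}

\title[Brill-Noether theory and the Picard group of a $K3$ surface]{Higher rank Brill-Noether theory and the Picard group of a $K3$ surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $C$ be a smooth ample curve on a $K3$ surface $S$ of arbitrary Picard number. Assume either that $C$ has gonality at least $10$ and large genus, or that $C$ is Brill-Noether general of genus $11$ or at least $13$. For a set of slopes of positive measure, we bound sharply the number of sections of semistable bundles of all ranks on $C$, and we prove that the bundles which come close to the bound extend to $S$. Up to a twist by $\oo_S(C)$, every line bundle on $S$ is the determinant of such an extension. This gives a necessary and sufficient condition of Donagi-Morrison type for a line bundle on $C$ to come from $S$, and a converse of Lazarsfeld's theorem in higher rank.
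\end{abstract}
\maketitle

\section{Introduction and statement of the results}
Let $S$ be a complex $K3$ surface, $L$ an ample line bundle on it and $C\in|L|$ a smooth curve of genus $g$. How much of $\Pic(S)$ can be read off from the Brill-Noether theory of $C$? Lazarsfeld \cite{laz} proved that, if $\Pic(S)=\Z\cdot L$, then $C$ is \emph{Brill-Noether general}, that is, it has no $g^r_d$ with $\rho(g,r,d)<0$. Donagi and Morrison \cite{dm} conjectured, more precisely, that series with $\rho<0$ are always contained in restrictions of suitable line bundles on $S$, and they proved this for pencils. Lelli-Chiesa \cite{lc1} treated nets on curves of maximal gonality by studying the Harder-Narasimhan filtrations of Lazarsfeld-Mukai bundles. Further cases are in \cite{lc2} and \cite{ah}, while the appendix to \cite{lc2} shows that the conjecture fails in its original form.

Any statement of this kind concerns only a small part of $\Pic(S)$. Indeed, by a theorem of Shatova \cite{sha}, series with $\rho<0$ occur on $C$ only if $(S,L)$ lies on one of finitely many Noether-Lefschetz divisors. Vector bundles see more. Farkas and Ortega \cite{fo} showed that the Noether-Lefschetz divisor $\NL^4_{11,13}\subset M_{11}$ is defined by a Brill-Noether condition in rank $2$, and its general point is a Petri curve by \cite[Theorem 1.5]{lc1}.

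We prove that, once all ranks are allowed, the Brill-Noether theory of $C$ sees \emph{every} line bundle on $S$. Given real numbers $t,\varepsilon>0$, we call a triple $(n,d,k)$ of positive integers \emph{$(t,\varepsilon)$-extremal} if
$$
d\leq (2g-2)\,t\,n\qquad\textrm{and}\qquad k>n\bigl(1+(g-1)t^2\bigr)-\varepsilon .
$$

\begin{thm}\label{main}
There is an absolute constant $g_0$ with the following property. Let $S,L,C$ be as above, and assume one of the following:
\begin{itemize}
\item[(A)] $C$ has gonality at least $10$ and $g\geq g_0$;
\item[(B)] $C$ is Brill-Noether general, and $g=11$ or $g\geq 13$.
\end{itemize}
Then there is a set $T\subset[\frac13,\frac23]$ of positive Lebesgue measure such that, for every $t\in T$, the following hold for some $\varepsilon>0$.
\begin{itemize}
\item[(a)] A semistable bundle of rank $n$ and slope at most $(2g-2)t$ on $C$ has at most $n(1+(g-1)t^2)$ independent sections.
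\item[(b)] Let $(n,d,k)$ be $(t,\varepsilon)$-extremal. Every $\mu_L$-semistable torsion free sheaf on $S$ with Mukai vector $(n,D,k-n)$, where $D\cdot L=d$, is locally free. Restriction to $C$ is a bijection from the isomorphism classes of these sheaves to those of semistable bundles on $C$ of rank $n$ and degree $d$ with at least $k$ sections. Stable sheaves correspond to stable bundles.
\item[(c)] For every $M\in\Pic(S)$ there are infinitely many $(t,\varepsilon)$-extremal triples with $\gcd(n,d)=1$ for which some $\mu_L$-stable bundle as in \emph{(b)} has $D\in M+\Z\cdot L$.
\end{itemize}
In case \emph{(A)} the complement of $T$ in $[\frac13,\frac23]$ has measure $O(\log g/\sqrt g)$. In case \emph{(B)} both $T$ and $\varepsilon$ depend only on $g$.
\end{thm}

The bound in (a) is sharp by (b) and (c). No assumption is made on the Picard number, $L$ need not be primitive in case (A), and $C$ need not be general in $|L|$. The genera in (B) are those of Mukai's program; in the other genera a general $K3$ section lies on a positive dimensional family of $K3$ surfaces.

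For coprime $n,d$, let $B(n,d,k)$ be the locus of stable bundles of rank $n$ and degree $d$ on $C$ with at least $k$ sections. In the extremal range, the Picard lattice takes over the role of the Brill-Noether number.

\begin{cor}\label{cor1}
Under the hypotheses of Theorem \ref{main}, fix $t\in T$ and the corresponding $\varepsilon$.
\begin{itemize}
\item[(a)] Let $(n,d,k)$ be $(t,\varepsilon)$-extremal with $\gcd(n,d)=1$. The connected components of $B(n,d,k)$ correspond bijectively to the classes $D\in\Pic(S)$ such that
$$D\cdot L=d,\qquad D^2\geq 2n(k-n)-2.$$
The component corresponding to $D$ is irreducible of dimension $D^2-2n(k-n)+2$.
\item[(b)] A line bundle $A$ on $C$ extends to $S$ if and only if $A\otimes\omega_C^a\simeq\det F$ for some $a\in\Z$ and some stable bundle $F$ such that $(\rk\,F,\deg F,h^0(C,F))$ is $(t,\varepsilon)$-extremal.
\end{itemize}
\end{cor}

Unlike the lifting theorems for linear series, part (b) is an equivalence, and it imposes no speciality condition on $A$ itself. We also obtain a converse of Lazarsfeld's theorem.

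\begin{cor}\label{cor2}
Let $g=11$ or $g\geq13$. There is a set $\mathcal E_g$ of triples $(n,d,k)$ with $\gcd(n,d)=1$ such that, for every $S,L,C$ of genus $g$, the following are equivalent:
\begin{itemize}
\item[(i)] $\Pic(S)=\Z\cdot L$;
\item[(ii)] $C$ is Brill-Noether general and, for all $(n,d,k)\in\mathcal E_g$, the locus $B(n,d,k)$ has at most one connected component and is empty unless $2g-2$ divides $d$.
\end{itemize}
\end{cor}

Thus $\NL^4_{11,13}$ is an instance of a general rule: in these genera, every Noether-Lefschetz divisor is detected by Brill-Noether theory in some rank.

The closest earlier results belong to Mukai's program \cite{muk2}, \cite{abs}, \cite{f1}, which identifies certain Brill-Noether loci on $C$ with moduli spaces of sheaves on $S$. For $\Pic(S)=\Z\cdot L$, fixed rank and $g\gg0$, Feyzbakhsh \cite{f2} does so for loci of higher dimension, and she asks what happens for arbitrary Picard number. Feyzbakhsh and Li \cite{fl} prove the bound
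$$h^0(C,F)<n+\frac{g\,d^2}{4n(g-1)^2}+\frac ng$$
for semistable bundles of slope $d/n\leq g-1$, provided that $L^2$ divides the degree of every line bundle on $S$. That hypothesis excludes the line bundles we most want to detect. Moreover, we need a bound with no error growing with $n$, because we fix the genus and let the rank go to infinity.

Our method is that of \cite{lc1}: we study the Harder-Narasimhan filtration of a Lazarsfeld-Mukai bundle, now associated with a vector bundle on $C$. The filtration is controlled by three linear forms in the Mukai vector. These are real parts of central charges of Bridgeland \cite{bri} and are modelled on the walls in \cite{f1}, \cite{fl}, although we use no stability conditions on the derived category. The new point is a Diophantine condition on $t$, which keeps it away from the slopes of spherical bundles and makes all estimates independent of the rank. It recalls the role of exceptional slopes in the work of Dr\'ezet and Le Potier \cite{dl}. We do not compute $g_0$, we do not bound the ranks needed in (c), and we do not claim that restriction is an isomorphism of schemes.

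Section \ref{back} fixes notation, and Section \ref{adm} introduces admissible values of $t$. The bound and the extension theorem are proved in Section \ref{lm}, and the restriction theorem in Section \ref{res}. Section \ref{exist} shows that admissible values exist. The proofs of the results above are completed in Section \ref{end}.

\section{Semistable sheaves on $K3$ surfaces}\label{back}
We set $G:=g-1=L^2/2$ and assume $G\geq10$. For $D\in\Pic(S)$, put
$$c(D):=\frac{D\cdot L}{2G},\qquad \nu(D):=2G\,c(D)^2-D^2.$$
By the Hodge Index Theorem $\nu(D)\geq0$, and $\nu(D)$ depends only on $D$ modulo $\Z\cdot L$. A coherent sheaf $X$ has Mukai vector $v(X)=(r,D,s)$, where $r=\rk\,X$, $D=c_1(X)$ and $s=\chi(X)-r$. We write
$$\vb(X):=(r,c,s)\in\R^3,\qquad c=c(D),$$
and regard $r,c,s$ as additive functions of $X$. For instance $\vb(\oo_S)=(1,0,1)$, and a bundle of rank $n$ and degree $d$ on $C$ has $\vb=(0,n,d-nG)$.

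Slopes on $S$ are normalized as $\mu=c/r$, so that tensoring by $L$ adds $1$. The \emph{slopes of} a torsion free sheaf are those of the factors of its Harder-Narasimhan (HN) filtration. Its \emph{stable factors} are the torsion free $\mu_L$-stable sheaves obtained by refining this filtration (cf. \cite{hl}). Subsheaves of a trivial bundle have slopes $\leq0$, and globally generated torsion free sheaves have slopes $\geq0$. If $X'\subset X$ are torsion free, then $\mu_{\max}(X')\leq\mu_{\max}(X)$; if they have the same rank, then also $\mu_{\min}(X')\leq\mu_{\min}(X)$.

We use the following standard facts, where $v^2=D^2-2rs$.
\begin{thm}\label{moduli}
Let $v=(r,D,s)$ with $r>0$.
\begin{itemize}
\item[(a)] If a $\mu_L$-stable sheaf has Mukai vector $v$, then $v^2\geq-2$ \emph{(\cite{muk1})}.
\item[(b)] If $\gcd(r,D\cdot L)=1$ and $v^2\geq-2$, the moduli space $M(v)$ of $\mu_L$-stable sheaves with Mukai vector $v$ is a nonempty irreducible projective variety of dimension $v^2+2$ \emph{(\cite{yos}, \cite{kls}, \cite[Chapter 10]{huy})}.
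\end{itemize}
\end{thm}

Set $q:=Gc^2-rs=(v^2+\nu(D))/2$. We call $(r,D,s)$ a \emph{peak} if
$$r>0,\qquad D^2-2rs=-2,\qquad \nu(D)<2 .$$
A $\mu_L$-stable sheaf has $q\geq-1$, and $q\geq0$ unless its Mukai vector is a peak. Peaks satisfy
\begin{equation}\label{peak}
Gc^2<rs\leq Gc^2+1,
\end{equation}
so in particular $s\geq1$. Tensoring by $L$ preserves $q$ and permutes the peaks. The only peak with $c=0$ is $v(\oo_S)$.

\section{Admissible slopes}\label{adm}
For $x,y\in\R$, let $p(x):=(1,x,Gx^2)$ and
$$\lambda_{x,y}(r,c,s):=s-G(x+y)c+Gxy\,r .$$
This linear form vanishes on $p(x)$ and $p(y)$. One has
\begin{align}
\lambda_{x,y}&=-Gr(\mu-x)(y-\mu)-q/r\qquad(r>0),\label{id1}\\
\lambda_{x,y}-\lambda_{x',y}&=G(x'-x)(c-yr).\label{id2}
\end{align}
Given $t\in[\frac13,\frac23]$, put $u:=1/(Gt)$. Since $G\geq10$, we have $u<t$ and $t+u<1$. Consider the intervals
$$I_1=[t-1,t],\qquad I_2=[-u,t],\qquad I_3=[t-1,-u],$$
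and let $\lambda_i:=\lambda_{x,y}$ for $I_i=[x,y]$. If $F$ is a bundle of rank $n$ on $C$, then
\begin{equation}\label{values}
\begin{gathered}
\lambda_2(\oo_S)=0,\qquad \lambda_3(\oo_S)=1/t,\\
\lambda_1(F)=\deg F-2Gtn,\qquad \lambda_3(F)=\lambda_1(F)+n(1+Gt^2)/t.
\end{gathered}
\end{equation}

\begin{defn}
The number $t$ is \emph{admissible} if there is $0<\kappa<1$ such that, for each of the three intervals $I_i=[x,y]$ and each peak with slope $\mu\in I_i$, one has
\begin{equation}\label{cond}
Gr^2(\mu-x)(y-\mu)\geq1/\kappa .
\end{equation}
The single exception allowed is the peak $v(\oo_S)$ for the interval $I_2$.
\end{defn}

Until the end of Section \ref{res}, we fix an admissible $t$. The constants implied by $O(\cdot)$ depend only on $G,t,\kappa$, and \emph{never on the rank of a sheaf}.

\begin{lem}\label{rigid}
Let $[x,y]$ be $I_2$, $I_3$ or an integral translate of $I_1$, and let $X$ be torsion free with slopes in $[x,y]$. Then $\lambda_{x,y}(X)\leq0$. Moreover:
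\begin{itemize}
\item[(a)] Let $[x,y]$ be $I_1$ or $I_3$. Let $X^+$ be the part of the HN filtration with slopes $>(x+y)/2$, and $X^-:=X/X^+$. Then
\begin{align*}
\vb(X^+)&=\rk(X^+)\,p(y)+O(|\lambda_{x,y}(X)|),\\
\vb(X^-)&=\rk(X^-)\,p(x)+O(|\lambda_{x,y}(X)|).
\end{align*}
\item[(b)] If $X\neq0$ has slopes in $(-u,0]$ and $\lambda_2(X)=0$, then $H^0(S,X)\neq0$.
\end{itemize}
\end{lem}
\begin{proof}
Consider a stable factor of $X$, different from $\oo_S$ if $[x,y]=I_2$. Put $w:=Gr(\mu-x)(y-\mu)\geq0$, so that $-\lambda_{x,y}=w+q/r$ by (\ref{id1}). If $q<0$, its Mukai vector is a peak and (\ref{cond}) gives $|q|/r\leq1/r\leq\kappa w$. Whatever the sign of $q$, we get
\begin{equation}\label{wq}
-\lambda_{x,y}\geq(1-\kappa)\max\{w,|q|/r\}.
\end{equation}
Since $\lambda_2(\oo_S)=0$, the first assertion follows by additivity.

Let $z$ be an endpoint closest to $\mu$. Then $r|\mu-z|=O(w)$ and $s-Grz^2=Gr(\mu^2-z^2)-q/r$. Hence the factor has $\vb=r\,p(z)+O(|\lambda_{x,y}|)$. All factors contribute to $\lambda_{x,y}(X)$ with the same sign, so summing gives (a).

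In case (b) every stable factor has $\lambda_2=0$ and $w>0$. By (\ref{wq}), they are all isomorphic to $\oo_S$.
\end{proof}

For a coherent sheaf $X$, let $X_{>t}\subset X$ be the preimage of the part with slopes $>t$ of the HN filtration of $X/\mathrm{torsion}$. We define
$$e(X):=(c-tr)(X_{>t})\geq0.$$
If $X$ contains a nonzero vector bundle on $C$, then $e(X)\geq1$.

\begin{lem}\label{free}
If $X$ is torsion free with slopes in $[t-1,t+1]$, then
$$\mathrm{length}(X^{\vee\vee}/X)\leq2G\,e(X)-\lambda_1(X).$$
\end{lem}
\begin{proof}
Let $Y=X^{\vee\vee}$. Lemma \ref{rigid} gives $\lambda_1(Y/Y_{>t})\leq0$ and $\lambda_{t,t+1}(Y_{>t})\leq0$. By (\ref{id2}), we have $\lambda_1=\lambda_{t,t+1}+2G(c-tr)$. Thus $\lambda_1(Y)\leq2G\,e(Y)=2G\,e(X)$, while $\lambda_1(Y)-\lambda_1(X)$ is the length of $Y/X$.
\end{proof}

\section{Lazarsfeld-Mukai bundles associated with vector bundles}\label{lm}
Let $F$ be a semistable bundle on $C$ of rank $n$ and degree $d\leq2Gtn$. By (\ref{values}),
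\begin{equation}\label{sub}
\lambda_1(F')\leq0\quad\textrm{for every subsheaf }F'\subset F .
\end{equation}
Put $V:=H^0(C,F)$ and $k:=\dim V$, and assume $k>0$. Let $F_0\subset F$ be the subsheaf generated by $V$, and $n_0$ its rank. The Lazarsfeld-Mukai bundle of $F$ is the dual of the bundle $K$ defined by
$$0\to K\to V\otimes\oo_S\to F_0\to0 .$$
Note that $K$ has slopes $\leq0$ and $H^0(S,K)=0$. Each step $N$ of the HN filtration of $K$ defines a globally generated sheaf $E_N:=(V\otimes\oo_S)/N$, which sits in a sequence
\begin{equation}\label{EN}
0\to K/N\to E_N\to F_0\to0 .
\end{equation}
As $K/N$ is torsion free, the torsion of $E_N$ injects into $F_0$.

\begin{lem}\label{key}
For every such $N$, one has $\lambda_2(N)\geq G(1-t-u)\,e(E_N)$.
\end{lem}
\begin{proof}
Let $X:=(E_N)_{>t}$ and $X':=X\cap(K/N)$. The sheaf $X'$ is torsion free with slopes $\leq0$. Multiplication by the equation of $C$ embeds $(X/\mathrm{torsion})\otimes L^\vee$ in $X'$ as a subsheaf of the same rank. Hence $X'$ has slopes $>t-1$, and $\lambda_1(X')\leq0$ by Lemma \ref{rigid}. Since $X/X'\subset F$, inequality (\ref{sub}) gives $\lambda_1(X)\leq0$. By (\ref{id2}),
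$$\lambda_2(X)=\lambda_1(X)-G(1-t-u)\,e(E_N)\leq-G(1-t-u)\,e(E_N).$$
The quotient $E_N/X$ is torsion free with slopes in $[0,t]$, so $\lambda_2(E_N/X)\leq0$. We conclude because $\lambda_2(\oo_S)=0$ implies $\lambda_2(N)=-\lambda_2(E_N)$.
\end{proof}

Apply this to the part $N$ of the HN filtration with slopes $>-u$. Lemmas \ref{rigid} and \ref{key} give $\lambda_2(N)=0$. Since $H^0(S,K)=0$, Lemma \ref{rigid}(b) forces $N=0$. Thus \emph{all slopes of $K$ are at most $-u$}.

Let $K_0\subset K$ be the part with slopes $\geq t-1$, and let $K_-:=K/K_0$.

\begin{prop}\label{bound}
One has $k\leq n_0(1+Gt^2)$. If $\delta:=n_0(1+Gt^2)-k$, then
$$\lambda_3(K_0)=O(\delta),\qquad c(K_-)=(t-1)\,\rk\,K_-+O(\delta).$$
\end{prop}
\begin{proof}
Let $Y:=E_{K_0}$ and let $Y'$ be $Y$ modulo torsion. By (\ref{EN}), the sheaf $Y'\otimes L^\vee$ embeds in $K_-$, so $Y'$ has slopes in $[0,t)$. Lemma \ref{rigid} applied to $Y'$, and (\ref{sub}) applied to the torsion of $Y$, give $\lambda_1(Y)\leq0$. From (\ref{values}), (\ref{id2}) and (\ref{EN}) we get
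\begin{align*}
\lambda_3(K)&=-\delta/t-\lambda_1(F_0),\\
\lambda_3(K_-)&=\lambda_1(Y)-\lambda_1(F_0)+G(t+u)\bigl(c-(t-1)r\bigr)(K_-).
\end{align*}
Subtracting, we find
$$-\delta/t=\lambda_3(K_0)+\lambda_1(Y)+G(t+u)\bigl(c-(t-1)r\bigr)(K_-).$$
The three terms on the right are $\leq0$, the first because $K_0$ has slopes in $I_3$. All assertions follow.
\end{proof}

We come to the extension theorem.

\begin{prop}\label{lift}
There is $0<\varepsilon<1$, depending only on $G,t,\kappa$, such that the following holds whenever $k>n(1+Gt^2)-\varepsilon$. Let $N\subset K$ be the part of the HN filtration with slopes $>(t-1-u)/2$. Then $E:=E_N$ is a $\mu_L$-semistable vector bundle with $\rk\,E=n$ and $s(E)=k-n$, and the map $E\to F$ induces an isomorphism $E|_C\simeq F$. If $F$ is stable, then $E$ is $\mu_L$-stable.
\end{prop}
\begin{proof}
Proposition \ref{bound} gives $n_0=n$ and $0\leq\delta<\varepsilon$. We will use repeatedly that an integer which is $O(\delta)$ vanishes, provided that $\varepsilon$ is small.

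Let $m:=\rk(K/N)$. By Proposition \ref{bound} and Lemma \ref{rigid}(a) applied to $K_0$,
$$\vb(N)=(k-m)\,p(-u)+O(\delta),\qquad c(K/N)=(t-1)m+O(\delta).$$
We have $c(K)=-n$ and $uk=n(t+u)+O(\delta)$. Hence $(n-m)(1-t-u)=O(\delta)$, that is, $m=n$. As $k-n=nGt^2-\delta$, we obtain
$$\vb(E)=k\,(1,0,1)-(k-n)\,p(-u)+O(\delta)=n\,p(t)+O(\delta).$$
In particular $s(E)=k-n$ and $\lambda_1(E)=O(\delta)$.

Since $\lambda_2(N)=O(\delta)$, Lemma \ref{key} gives $e(E)=O(\delta)$. The torsion of $E$ is a subsheaf of $F_0$, so it must vanish. Now $E$ is globally generated and $E\otimes L^\vee\subset K/N$, so $E$ has slopes in $[0,1]$. By Lemma \ref{free} it is locally free.

The surjection $E|_C\to F_0$ between bundles of rank $n$ is an isomorphism. Therefore
$$0\leq d-\deg F_0\leq2Gtn-2G\,c(E)=O(\delta),$$
and $F_0=F$. Finally, a saturated subsheaf of $E$ is locally free and restricts to a subsheaf of $F$ of the same rank and degree. So the (semi)stability of $F$ implies that of $E$.
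\end{proof}

\section{Restriction to the curve}\label{res}
We now prove the converse. As in Bogomolov's restriction theorem, the argument uses the elementary modification along a destabilizing quotient.

\begin{prop}\label{restrict}
After decreasing $\varepsilon$, in terms of $G,t,\kappa$ only, the following holds. Let $(n,d,k)$ be $(t,\varepsilon)$-extremal, and let $E$ be a $\mu_L$-semistable torsion free sheaf with $v(E)=(n,D,k-n)$ and $D\cdot L=d$. Then $E$ is locally free, and $F:=E|_C$ is semistable with $h^0(C,F)=k$. Moreover, $E$ is isomorphic to the bundle associated with $F$ by Proposition \ref{lift}.
\end{prop}
\begin{proof}
Put $\alpha:=tn-c(E)\geq0$ and $\delta:=n(1+Gt^2)-k<\varepsilon$, so that $\vb(E)=n\,p(t)-(0,\alpha,\delta)$. The slope $\mu=t-\alpha/n$ of $E$ lies in $(0,t]$. Lemma \ref{rigid} gives
$$0\geq\lambda_2(E)=G(t-u)\alpha-\delta .$$
Hence $\delta\geq0$, $\alpha=O(\delta)$ and $\vb(E)=n\,p(t)+O(\delta)$. Since $e(E)=0$, Lemma \ref{free} shows that $E$ is locally free.

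Suppose that $F$ has a quotient bundle $Q$ of rank $m>0$ and slope $<d/n$. Then $\lambda_1(Q)<0$, so $E':=\ker(E\to Q)$ satisfies $\lambda_1(E')\geq\lambda_1(E)$. As $E\otimes L^\vee\subset E'\subset E$, the slopes of $E'$ lie in $[\mu-1,\mu]$. Let $E'_0\subset E'$ be the part with slopes $\geq t-1$, and $E'_-:=E'/E'_0$. Then
$$0\leq\bigl((t-1)r-c\bigr)(E'_-)\leq\alpha .$$
By (\ref{id2}) we have $\lambda_1=\lambda_{t-2,t-1}+2G((t-1)r-c)$, so Lemma \ref{rigid} gives $\lambda_1(E'_-)\leq2G\alpha$. It follows that
$$0\geq\lambda_1(E'_0)\geq\lambda_1(E)-2G\alpha=O(\delta).$$

Let $E_1\subset E'$ be the part with slopes $>t-\frac12$, and $r_1$ its rank. By Lemma \ref{rigid}(a),
$$\vb(E_1)=r_1\,p(t)+O(\delta),\qquad c(E'/E_1)=(t-1)(n-r_1)+O(\delta).$$
Comparing with $c(E')=tn-m+O(\delta)$, we find $n-r_1=m$. Thus $E_2:=E/E_1$ has $\vb(E_2)=m\,p(t)+O(\delta)$ and sits in a sequence
$$0\to E'/E_1\to E_2\to Q\to0 .$$
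The preimage of $(E_2)_{>t}$ in $E$ satisfies $c-tr\leq0$, because $E$ is semistable. Therefore
$$e(E_2)\leq-(c-tr)(E_1)=O(\delta).$$
The torsion of $E_2$ injects into $Q$, hence it vanishes. The slopes of $E_2$ are at least $\mu$, and they are at most $t+\frac12$ since $E_2\otimes L^\vee\subset E'/E_1$. By Lemma \ref{free}, the sheaf $E_2$ is locally free. Then $Q\simeq E_2|_C$ has slope at least $2G\mu=d/n$, a contradiction. So $F$ is semistable.

Since $0<\mu<1$, we have $H^2(S,E)=H^0(S,E\otimes L^\vee)=0$. Hence
$$h^0(C,F)\geq h^0(S,E)\geq\chi(E)=k.$$
Proposition \ref{bound} gives $h^0(C,F)<k+1$, so $V=H^0(C,F)=H^0(S,E)$ has dimension $k$.

The evaluation map $V\otimes\oo_S\to E$ sends $K$ into $E\otimes L^\vee$, which is semistable of slope $\leq t-1$. It therefore kills the subsheaf $N$ of Proposition \ref{lift}, whose slopes are $>t-1$. The induced map $E_N\to E$ is an isomorphism along $C$. The zero divisor of its determinant is disjoint from the ample curve $C$, so it is empty.
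\end{proof}

\section{Existence of admissible slopes}\label{exist}
We first treat case (A). In the next two statements all implied constants are absolute.

\begin{lem}\label{count}
The sum of $1/r^2$ over all peaks with slope in $[0,1)$ is $O(\sqrt G\log G)$.
\end{lem}
\begin{proof}
Write $L=iL_0$ with $L_0$ primitive. The form $\nu$ is positive definite on the lattice $\Pic(S)/\Z\cdot L_0$, whose rank is at most $19$. The Gram determinant of independent classes $D_1,\dots,D_j$ is $|\mathrm{disc}(L_0,D_1,\dots,D_j)|/L_0^2\geq1/L_0^2$.

By Blichfeldt's theorem \cite{bli}, a convex body in $\R^j$ whose lattice points span $\R^j$ affinely contains at most $j!\,\mathrm{vol}/\mathrm{covol}+j$ of them. We apply this in the span of the classes with $\nu<2$, and find that there are $O(\sqrt{L_0^2})$ such classes. So only $O(\sqrt G)$ classes of $\Pic(S)/\Z\cdot L$ have $\nu<2$.

Fix a representative $D$ of one of them. If $(r,D+aL,s)$ is a peak, then $r$ divides
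$$f(a):=Ga^2+(D\cdot L)a+D^2/2+1.$$
For fixed $r$, the peaks of this form with slope in $[0,1)$ therefore give distinct roots of $f$ modulo $r$. A primitive quadratic polynomial has at most $2\ell^{\,j/2}$ roots modulo a prime power $\ell^j$, hence $O(r^{2/3})$ roots modulo $r$. Let $\gamma$ be the content of $f$, which divides $G$. If $b=\gcd(r,\gamma)$ and $r=br'$, then $f$ has $O(b\,r'^{\,2/3})$ roots modulo $r$. The contribution of $D$ to the sum is thus
$$O\Bigl(\sum_{b\mid G}\sum_{r'\geq1}b^{-1}r'^{\,-4/3}\Bigr)=O(\log G).\qedhere$$
\end{proof}

\begin{prop}\label{caseA}
If $G$ is large and $C$ has gonality at least $10$, the set of non-admissible $t\in[\frac13,\frac23]$ has measure $O(\log G/\sqrt G)$.
\end{prop}
\begin{proof}
Take $\kappa=9/10$. We have $\frac3{2G}\leq u\leq\frac3G$, and the three intervals have length at least $\frac14$. So a peak $(r,D,s)$ which violates (\ref{cond}) has slope within $9/(Gr^2)$ of one of $t$, $t-1$, $-u$. By Lemma \ref{count} and periodicity, the first two possibilities exclude a set of measure $O(\log G/\sqrt G)$. In the third, the interval is $I_2$ or $I_3$, the peak is not $v(\oo_S)$, and $|c|\leq12r/G$.

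Assume $r=1$. Then $D\neq0$, $D^2=2s-2\geq0$ and $m:=|D\cdot L|\leq24$. One of $\pm D$ has two independent sections, which remain independent on $C$ because $m<L^2$. Hence $m\geq10$. If $\mu=-m/(2G)$, the interval is $I_3$, and the left hand side of (\ref{cond}) is
$$\Bigl(1-t-\frac m{2G}\Bigr)\Bigl(\frac m2-\frac1t\Bigr)\geq6-5t-\frac1t+O(1/G)\geq\frac76+O(1/G).$$
If $\mu=m/(2G)$, the interval is $I_2$, and the left hand side is $(\frac m2+\frac1t)(t-\frac m{2G})>2$. In both cases (\ref{cond}) holds for large $G$.

Assume $r\geq2$. By (\ref{peak}),
$$rs\leq2(rs-1)\leq2Gc^2\leq288\,r^2/G,$$
that is, $r\geq Gs/288$. In particular $r$ is large, so $-\mu\geq u-9/(Gr^2)>1/G$. The triple $(s,-D,r)$ is again a peak. Its slope is positive, and by (\ref{peak}) it equals $|c|/s<1/(G|\mu|)<1$. Since $|dt/du|\leq G$, the peak $(r,D,s)$ excludes a set of values of $t$ of measure $O(1/r^2)=O(1/(Gs)^2)$. By Lemma \ref{count} applied to the peaks $(s,-D,r)$, these sets have total measure $O(G^{-3/2}\log G)$.
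\end{proof}

We turn to case (B), where the peaks do not depend on the surface.

\begin{lem}\label{short}
If $C$ is Brill-Noether general and $G\geq10$, every $D\in\Pic(S)$ with $\nu(D)<2$ belongs to $\Z\cdot L$.
\end{lem}
\begin{proof}
Suppose not. After changing sign and adding a multiple of $L$, we may assume $b:=c(D)\in[0,\frac12]$. If $b=0$, then $\nu(D)=-D^2$ is even, so $D=0$. Thus $b>0$. For $A:=\oo_C(D)$, Riemann-Roch on $S$ gives
$$h^0(A)\geq\chi(D)>1+Gb^2,\qquad h^1(A)\geq\chi(L-D)>1+G(1-b)^2 .$$
Put $z:=Gb(1-b)$. If $z\geq2$, then $h^0(A)h^1(A)>1+G+z(z-2)\geq g$. If $z<2$, then $b(1-b)<\frac15$, whence $(1-b)^2>\frac12$. As $h^0(A)\geq2$, again $h^0(A)h^1(A)>g$. So $A$ has negative Brill-Noether number, a contradiction.
\end{proof}

\begin{prop}\label{caseB}
Let $G=10$ or $G\geq12$. There are $0<\kappa<1$ and a set of positive measure of values $t\in[\frac13,\frac23]$, both depending only on $G$, for which \emph{(\ref{cond})} holds whenever $C$ is Brill-Noether general.
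\end{prop}
\begin{proof}
By Lemma \ref{short}, the peaks correspond to the integral solutions of $rs=Gc^2+1$ with $r>0$. Let $j:=G/2$ if $G$ is even and $j:=(G+3)/2$ if $G$ is odd. We first consider $t_0:=j/G\in(\frac13,\frac23)$, for which $u=1/j$.

No endpoint of the three intervals is the slope of a peak. Indeed, $r$ is coprime to both $G$ and $c$, and $j$ does not divide $G+1$. We claim that the left hand side of (\ref{cond}) is always $>1$, apart from the permitted exception. Set
$$P:=jr-Gc,\qquad P':=Gc+(G-j)r,\qquad P'':=jc+r .$$
For $I_1,I_2,I_3$, this left hand side equals $PP'/G$, $PP''/j$ and $P'(-P'')/j$ respectively. In each case both factors of the numerator are positive integers. We will use the following remark: if $x,y\geq1$ and $xy\leq j$, then
\begin{equation}\label{convex}
jx+Gy\leq\max\{j^2+G,\ j+Gj\}=j(G+1).
\end{equation}

For $I_1$, we have $P+P'=Gr$. Hence $PP'\geq Gr-1>G$ if $r\geq2$, while $PP'=j(G-j)>G$ if $r=1$.

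For $I_2$, we have $jP+GP''=r(j^2+G)$. Since $2j\geq G$, the inequality $PP''\leq j$ and (\ref{convex}) force $r=1$, and the peak is $v(\oo_S)$.

For $I_3$, we have $jP'+G(-P'')=r(j(G-j)-G)$. If $P'(-P'')\leq j$, then (\ref{convex}) gives $r\leq3$ for even $G\geq10$, and $r\leq4$ for odd $G\geq13$. The slope lies in $(-\frac12,0)$, so $c=-1$ and $r\in\{3,4\}$. The product $P'(-P'')$ is then
$$j(j-3)\quad(G\textrm{ even}),\qquad \tfrac{G-9}2\,(j-3)\ \textrm{ or }\ (G-6)(j-4)\quad(G\textrm{ odd}).$$
Each of these exceeds $j$, which proves the claim.

The endpoints are rational, so the left hand side of (\ref{cond}) tends to infinity with $r$. We can therefore fix $\kappa<1$ such that (\ref{cond}) holds strictly at $t_0$.

Now let $|t-t_0|<\eta$. A peak violating (\ref{cond}) at $t$ has slope within $O(1/r^2)$ of an endpoint $x(t)$, and $x(t)=x(t_0)+O(\eta)$. There are only finitely many peaks of bounded rank with slope in $[-1,1]$, so $r\to\infty$ as $\eta\to0$. Write $x(t_0)=a/b$, and put $i:=bc-ar\neq0$. Then
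$$\frac{|i|}{br}=O(\eta)+O(1/r^2),$$
so $1/r=O(\eta/|i|)$ when $\eta$ is small. Moreover $r$ divides $Gi^2+b^2$, and the pair $(i,r)$ determines the peak. By the divisor bound, there are $O(|i|^{1/2})$ peaks for each $i$. Each excludes a set of values of $t$ of measure $O(1/r^2)=O(\eta^2/i^2)$. The total excluded measure is $O(\eta^2)$, which is less than $2\eta$ for small $\eta$.
\end{proof}

\section{The Picard group and Noether-Lefschetz divisors}\label{end}
\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ consist of the transcendental admissible numbers provided by Proposition \ref{caseA} or \ref{caseB}. For $t\in T$, take $\varepsilon$ as in Propositions \ref{lift} and \ref{restrict}. In case (B), both depend only on $g$.

Part (a) is Proposition \ref{bound}. It shows that a bundle on $C$ as in (b) has exactly $k$ sections. Propositions \ref{lift} and \ref{restrict} then give the bijection in (b), and show that $E$ is $\mu_L$-stable if $E|_C$ is stable.

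Conversely, let $E$ be $\mu_L$-stable, and suppose that $E|_C$ has a quotient bundle $Q$ of rank $0<m<n$ and slope $d/n$. Then $\lambda_1(Q)\leq0$, which is all that the construction of $E_2$ in Proposition \ref{restrict} requires. It gives a quotient bundle $E_2$ of $E$ with $E_2|_C\simeq Q$, contradicting the stability of $E$. This proves (b).

For (c), recall Vinogradov's theorem \cite{vin}: for irrational $\beta$, the numbers $n\beta$ are equidistributed modulo $1$ as $n$ runs over the primes. As $t$ is transcendental, Weyl's criterion shows that the points $(nt,nGt^2)$, with $n$ prime, are equidistributed in $\R^2/\Z^2$. So there are infinitely many primes $n$ and integers $a,s$ such that
$$\alpha:=tn-c(M)-a\in\Bigl(0,\frac\varepsilon{8G}\Bigr),\qquad \delta:=nGt^2-s\in\Bigl(\frac\varepsilon2,\varepsilon\Bigr).$$
Set $D:=M+aL$, $d:=D\cdot L$ and $k:=n+s$. For large $n$, the triple $(n,d,k)$ is $(t,\varepsilon)$-extremal. Furthermore $d/n$ tends to the irrational number $2Gt$, so $n$ eventually does not divide $d$, that is, $\gcd(n,d)=1$. Finally,
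$$D^2-2ns=2n(\delta-2Gt\alpha)+2G\alpha^2-\nu(M)\geq\frac{n\varepsilon}2-\nu(M),$$
which is positive for large $n$. By Theorem \ref{moduli}(b), there is a $\mu_L$-stable sheaf with Mukai vector $(n,D,s)$, and it is locally free by (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By the Hodge Index Theorem, only finitely many classes $D$ satisfy the conditions in (a). By Theorems \ref{moduli} and \ref{main}(b), restriction defines a bijective morphism
$$\coprod_D M(n,D,k-n)\longrightarrow B(n,d,k).$$
The source is projective, so this is a homeomorphism, and (a) follows. Since $L|_C=\omega_C$, part (b) is a restatement of Theorem \ref{main}(b) and (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix $t$ and $\varepsilon$ as in case (B), and let $\mathcal E_g$ be the set of $(t,\varepsilon)$-extremal triples with $\gcd(n,d)=1$. If $\Pic(S)=\Z\cdot L$, then $C$ is Brill-Noether general by \cite{laz}, and (ii) follows from Corollary \ref{cor1}(a).

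Conversely, assume (ii) and let $M\in\Pic(S)$. By Theorem \ref{main}(c), some class $D\in M+\Z\cdot L$ gives a component of $B(n,d,k)$ for a triple in $\mathcal E_g$. Hence $2g-2$ divides $d$. The class $D':=\frac d{2g-2}L$ has degree $d$ and satisfies $D'^2\geq D^2$, so it gives a component as well. There is only one, so $D=D'$ and $M\in\Z\cdot L$.
\end{proof}

The triples constructed in the proof of Theorem \ref{main}(c) depend on $M$ only through $M^2$ and $M\cdot L$. So, in the genera of Corollary \ref{cor2}, a single triple serves all Brill-Noether general curves on a given Noether-Lefschetz divisor. If $2g-2$ does not divide $M\cdot L$, all these curves carry a stable bundle whose rank, degree and number of sections occur on no smooth curve of genus $g$ generating the Picard group of a $K3$ surface.

\end{document}
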